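\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\fx}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Quasipositive knots bounding locally flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether the smooth and the topological slice genus of a knot are equal, even among quasipositive knots of a fixed smooth slice genus. We deduce that it is undecidable whether a piece of complex plane curve in the 4--ball has least genus among the locally flat surfaces with the same boundary.
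\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Lisca~\cite{Li1,Li2} determined which sums of lens spaces smoothly bound rational homology balls. As a result, whether a 2--bridge knot is smoothly slice, and what its concordance order is, can be settled by a finite calculation. It is natural to ask which questions about surfaces in the 4--ball admit such an answer for all knots. Here we show that a basic one does not: whether, for a given knot, the smooth and the topological category give the same minimal genus.

For a knot $K\subset S^3$, let $g_4(K)$ and $\gt(K)$ be the least genus of a connected, oriented surface in $B^4$ bounded by $K$ which is, respectively, smooth and locally flat. A braid is \emph{quasipositive} if it is a product of conjugates of positive Artin generators.

\begin{thm}\label{t:main}
Let $S\subset\N$ be a recursively enumerable set. For every sufficiently large $g$ there is a computable sequence of quasipositive braids whose closures are knots $K_m$, $m\in\N$, such that
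\begin{enumerate}
\item $g_4(K_m)=g$ for every $m$;
\item $\gt(K_m)<g$ if $m\in S$;
\item $\gt(K_m)=g$ if $m\notin S$.
\end{enumerate}
In particular, no algorithm decides whether $\gt(K)=g_4(K)$.
\end{thm}

Call a polynomial $f\in\Q(i)[z,w]$ \emph{admissible} if its zero set $V_f$ is nonsingular in the unit ball $B^4\subset\C^2$ and meets $S^3$ transversely in a knot. By the local Thom conjecture, proved by Kronheimer and Mrowka~\cite{KM}, the surface $V_f\cap B^4$ has least genus among the smooth surfaces with its boundary. Rudolph~\cite{Ru3} showed that this can fail for locally flat surfaces. The curves for which it fails have no effective description.

\begin{cor}\label{c:thom}
For every sufficiently large $g$, no algorithm decides, given an admissible $f$ such that $V_f\cap B^4$ has genus $g$, whether $V_f\cap B^4$ has least genus among the locally flat surfaces with the same boundary.
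\end{cor}

\begin{cor}\label{c:zfc}
If ZFC is consistent, there is a quasipositive knot $K$ for which the equality $\gt(K)=g_4(K)$ is true but not provable in ZFC.
\end{cor}

For special families the comparison of the two genera has been studied in detail. They can differ already for 2--bridge knots~\cite{FM}, and they differ for most torus knots~\cite{BFLL}. Liechti~\cite{Le} proved that for a positive braid knot they agree exactly when the absolute value of the signature is twice the Seifert genus; see~\cite{BLMT} for a related result on 3--braids. By Theorem~\ref{t:main}, no computable criterion extends Liechti's from positive to quasipositive braids. On the algorithmic side, the closest published result we know is the NP--hardness of the 4--ball Euler characteristic of links~\cite{MRST}.

Theorem~\ref{t:main} implies that $\gt$ is not computable. It says more, because the undecidable threshold is the value given by gauge theory, and for the knots $K_m$ that value can be read off the braid. The theorem leaves several things open. We do not determine whether $g_4$ is computable. Our genus $g$ is large, so we obtain nothing about the decidability of sliceness, or of bounding a rational homology ball.

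The proof encodes Hilbert's tenth problem. Adding a tube to a surface imposes a relation on the group of its complement. The tube may wind around a loop any number of times without changing the boundary, and these winding numbers are our unknowns. Multiplication comes from the following remark: if $h$ commutes with $X$ and $hph^{-1}=XpX^{-1}$, then $h^kph^{-k}=X^kpX^{-k}$, and if $X$ is the $j$--th power of an element then $X^k$ is its $jk$--th power. We force the equations on every competing surface by satellite operations.

Several ingredients are borrowed. Playing companions of large signature against the Cheeger--Gromov bound is due to Cochran and Teichner~\cite{CT}, and the $L^2$--estimates follow Cha~\cite{Ch} and Cha--Orr~\cite{CO}. Counting generators to bound the genus goes back to Gilmer~\cite{Gi}; see also~\cite{CMP}. Companions cancelling along an annulus appear in~\cite{CD}. Lemma~\ref{l:null} adapts a construction of Cochran, Friedl and Teichner~\cite{CFT}, and Lemma~\ref{l:qp} adapts one of Borodzik and Feller~\cite{BF}.

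Section~\ref{s:coro} derives the corollaries from the theorem. In Section~\ref{s:first} we construct the knots and prove (1) and (2). Section~\ref{s:alg} contains a calculation in the Alexander module, which is used in Section~\ref{s:second} to prove (3).

\section{Proof of Corollaries~\ref{c:thom} and~\ref{c:zfc}}\label{s:coro}

Throughout this section $K_m$ is a sequence given by Theorem~\ref{t:main} for a set $S$ which is recursively enumerable but not recursive.

\begin{proof}[Proof of Corollary~\ref{c:thom}]
Every quasipositive knot is the transverse intersection of $S^3$ with a complex plane curve~\cite{Ru1}. A small perturbation of the coefficients does not change the knot, so $K_m=V_f\cap S^3$ for some admissible $f$. Admissibility can be checked, and the pair $(S^3,V_f\cap S^3)$ triangulated, by the algorithms of real algebraic geometry~\cite{BPR}. Hence a search finds such an $f$, at least up to mirror image, which affects neither genus. By~\cite{KM} the genus of $V_f\cap B^4$ is $g_4(K_m)=g$. An algorithm as in the statement would therefore decide membership in $S$.
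\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:zfc}]
Let $S'$ be the set of $m$ such that ZFC proves $\gt(K_m)=g_4(K_m)$. This set is recursively enumerable. If $m\in S$, then Section~\ref{s:first} gives a proof in ZFC that $\gt(K_m)<g_4(K_m)$, so by consistency $S'$ is disjoint from $S$. Since $\N\setminus S$ is not recursively enumerable, some $m$ lies in neither set. Take $K=K_m$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}: first half}\label{s:first}

We write $\pi(K)$ for the group of a knot $K$, $M(K)$ for its 0--surgery and $-K$ for its reversed mirror image. The element of $\pi(-K)$ corresponding to $c\in\pi(K)$ is $\bar c$. Each knot group has a preferred meridian $t$, and a \emph{meridian} is any conjugate of $t$. The group of a connected sum is the amalgam along $t$ of the groups of the summands. We set
\[
\La=\Q[t^{\pm1}],\qquad \Phi=t^2-t+1 .
\]
Alexander modules are taken over $\La$ unless we say otherwise.

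If $A$ is a quotient of the Alexander module of $K$, then $\pi(K)$ acts on $A$ by affine maps through $A\rtimes\Z$. The element $t$ acts by multiplication by $t$. An element of the commutator subgroup acts as translation by its class, which we denote by the same letter. Since $t-1$ is invertible on $A$, each meridian $\mu$ has a unique fixed point $\fx\mu\in A$. We have $\fx t=0$ and $\fx{c\mu c^{-1}}=c\cdot\fx\mu$.

Let $\eta=\eta_1\cup\dots\cup\eta_k$ be an unlink in $S^3$, disjoint from $K$, whose components have linking number zero with $K$. To \emph{infect} $K$ along $\eta_i$ by a knot $J_i$ is to replace a tubular neighborhood of $\eta_i$ with the exterior of $J_i$, interchanging meridians and longitudes. The result is a knot $K'$ in $S^3$. There is a degree one map $M(K')\to M(K)$, which identifies the Alexander modules, the Blanchfield forms and the maximal metabelian quotients of the fundamental groups.

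\subsection*{The knots}

We first put Diophantine equations in a convenient form.

\begin{lem}\label{l:dio}
There are an integer $d$, a set $\PP\subset\{0,\dots,d\}^3$, and computable lists $\LL_m$ of integral linear forms in $z_0,\dots,z_d$, of length independent of $m$, such that the systems
\[
\DD_m:\qquad z_0=1,\qquad z_iz_j=z_l\quad\text{for } (i,j,l)\in\PP,\qquad \lambda(z)=0\quad\text{for }\lambda\in\LL_m
\]
have the following properties.
\begin{enumerate}
\item If $m\in S$ then $\DD_m$ has a solution in $\Z$.
\item If $m\notin S$ then $\DD_m$ has no solution in $\frac12\Z$.
\item For each $i\geq1$ we have $(i,0,i)\in\PP$, and $z_i+z_{i'}\in\LL_m$ for some $i'\geq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Ma} there is $f\in\Z[x_0,\dots,x_k]$ such that $f(m,x_1,\dots,x_k)=0$ has an integer solution exactly when $m\in S$. Introduce one unknown for each monomial in $x_0,\dots,x_k$ of degree at most $\max(2,\deg f)$, with $z_0$ standing for $1$, and impose all the product relations among these monomials. The equations $f=0$ and $x_0=mz_0$ become linear. If $x_i$ and $x_i^2$ both lie in $\frac12\Z$ then $x_i\in\Z$. This gives (1) and (2). To get (3), adjoin the negative of each unknown other than $z_0$, and add the equations $z_iz_0=z_i$.
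\end{proof}

The next lemma allows us to infect a knot without spoiling a given way of unknotting it.

\begin{lem}\label{l:curves}
Suppose that crossing changes inside disjoint balls $\beta_1,\dots,\beta_k$ turn $K$ into the unknot $U$. Any finite list of conjugacy classes in the commutator subgroup of $\pi(K)$ is represented by a link $\eta$, disjoint from the balls, such that $U\cup\eta$ is an unlink. The same crossing changes then unknot every infection of $K$ along $\eta$.
\end{lem}

\begin{proof}
Choose a representative link disjoint from the balls. Its components are null--homotopic in the solid torus $S^3\setminus U$. It can therefore be turned into an unlink split from $U$ by crossing changes among its own components, carried out along disjoint arcs in $S^3\setminus U$. Each $\beta_i$ is a neighborhood of an arc with ends on $U$, so by general position our arcs miss the balls. These crossing changes are then a homotopy in $S^3\setminus K$ as well. The last assertion holds because infection along a split unlink has no effect.
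\end{proof}

Let $T$ be the trefoil, with $\pi(T)=\langle t,y\mid tyt=yty\rangle$, and put
\[
u=tyt,\qquad h=u^2,\qquad b=yt^{-1}.
\]
Conjugation by $u$ interchanges $t$ and $y$. Hence $h$ is central in $\pi(T)$ and
\begin{equation}\label{e:klein}
ubu^{-1}=b^{-1}.
\end{equation}
The Alexander module of $T$ is $\La/\Phi$, and it is generated by $b$.

Let $B$ be the knot $8_{20}$. It has unknotting number one and Alexander polynomial $\Phi^2$, so its Alexander module is the cyclic module $\La/\Phi^2$. Choose $w$ in the commutator subgroup of $\pi(B)$ representing a generator. The meridian $\mu=wtw^{-1}$ satisfies $\fx\mu=w$.

Fix $r\geq0$. We use the following summands.
\begin{itemize}
\item One copy of $T$.
\item One copy of $B$ for each of the symbols $t_i,y_i$ $(1\le i\le d)$, $p_i$ $(0\le i\le d)$ and $s_k$ $(1\le k\le r)$. The symbol denotes the element $\mu$ of that copy.
\item One copy of $B$ for each $e\in\PP$. Its element $w$ is denoted $w_e$.
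\item A knot $Q_e$ for each $e\in\PP$, defined as follows. Let $q,q'$ be the elements $\mu$ of the two summands of $B\# B$. By Lemma~\ref{l:curves}, choose a curve in the class $\fx q+t\fx{q'}$. Infect $B\#B$ along it by a knot $J_e$, specified below, to obtain $Q_e$. Choose meridians $q_e,q'_e\in\pi(Q_e)$ which map to $q,q'$.
\end{itemize}
Counting two for each $Q_e$, the number of copies of $B$ is $n=3d+1+3|\PP|+r$. We set
\[
g=n+1 .
\]
By varying $r$ we obtain every sufficiently large $g$. Let $R$ be the connected sum of the knots $X\#-X$, where $X$ runs over the summands. Then $R$ is unknotted by changing $g$ positive and $g$ negative crossings.

Define elements of the commutator subgroup of $\pi(R)$ by
\[
X_0=b^2,\qquad X_i=t_iy_it_iu^{-1}\quad(1\le i\le d).
\]
Consider the following relations, where $e=(i,j,l)$ runs over $\PP$ in (R4) and (R5):
\begin{align}
&[h,t_i]=[h,y_i]=1,\qquad s_k=t; \tag{R1}\\
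&hp_ih^{-1}=X_ip_iX_i^{-1}; \tag{R2}\\
&X_0^{c_0}\cdots X_d^{c_d}=1\qquad\text{for each } \textstyle\sum c_iz_i\in\LL_m; \tag{R3}\\
&q_e=p_0,\qquad q'_e=p_j,\qquad [t,w_e]=1; \tag{R4}\\
&\bar q_e=(w_eX_i)\,p_0\,(w_eX_i)^{-1},\qquad \bar q'_e=(w_eX_l)\,p_j\,(w_eX_l)^{-1}; \tag{R5}\\
&\bar c=c\qquad\text{for } c=y,\ t_i,\ y_i,\ p_i,\ s_k,\ w_e. \tag{R6}
\end{align}
Each relator lies in the commutator subgroup. Represent the relators by curves as in Lemma~\ref{l:curves}, and let $L_m$ be obtained by infecting $R$ along these curves.

It remains to specify the companions. Call the elements of $\PP$ and the relations (R1)--(R6) \emph{constraints}, and number them $\nu=1,2,\dots$. Their number does not depend on $m$. Let
\[
R_0=(T\#-T)\ \#\ n\,(B\#-B)
\]
be the knot obtained by omitting all the infections. By Cheeger and Gromov~\cite{CG}, there is an integer $C_0$ which bounds the absolute values of all von Neumann $\rho$--invariants of $M(R_0)$ and of its 6--fold cyclic cover. Put
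\begin{equation}\label{e:N}
C_1=2C_0+24n,\qquad N_\nu=13^\nu C_1 .
\end{equation}
The companion used for the $\nu$--th constraint is the sum of $N_\nu$ copies of $T$.

The companions do not depend on $m$. The properties required of the curves in Lemma~\ref{l:curves} can be certified by a homotopy and a sequence of Reidemeister moves, so suitable curves can be found by search. Thus a diagram of $L_m$ is computable from $m$.

\begin{lem}\label{l:qp}
One can compute from $m$ a quasipositive braid whose closure $K_m$ is topologically concordant to $L_m$ and satisfies $g_4(K_m)=g$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:curves}, $L_m$ is unknotted by changing $g$ positive and $g$ negative crossings. Two changes of opposite sign can be made by two oriented band moves. The first changes the positive crossing and splits off a small positive meridian circle. We slide this circle along the knot to the negative crossing, where the second move absorbs it and changes that crossing. Hence $L_m$ bounds a ribbon surface of genus $g$.

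Every oriented ribbon surface is isotopic to a braided surface~\cite{Ru2}. So for some $s$ the knot $L_m$ is the closure of an $s$--strand braid which is a product of $s-1+2g$ \emph{bands}, that is, conjugates of Artin generators or of their inverses. Such a product can be found by search.

Let $D$ be the untwisted positive Whitehead double of the right--handed trefoil. It is strongly quasipositive~\cite{Ru4} and topologically slice~\cite{FQ}. We use the following step from~\cite[Section~2]{BF}. Take a braid word in the embedded band generators $a_{i,j}^{\pm1}$, which include the Artin generators, and choose a negative letter. One can add $k$ strands, replace the chosen letter with $k+1$ positive ones, and reindex all other letters by one rule, so that $D$ becomes tied with zero framing into the corresponding band of the canonical Seifert surface. The new closure is a satellite with companion $D$ of the old one, so the two are topologically concordant.

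Apply this step to the middle letter of a negative band $\beta\sigma^{-1}\beta^{-1}$. The band becomes a product of $k+1$ positive bands, and every other band remains a band of the same sign. The number of bands minus the number of strands does not change. After treating all negative bands we have a quasipositive braid for which this difference is $2g-1$. Its closure has smooth slice genus $g$ by~\cite{KM,Ru4}.
\end{proof}

This proves Theorem~\ref{t:main}(1). Since $\gt(K_m)=\gt(L_m)$, from now on we work with $L_m$.

\subsection*{The surfaces}

We say that a relation among elements of $\pi(K)$ \emph{holds over} a surface $F\subset B^4$ bounded by $K$ if it holds in $\pi_1(B^4\setminus F)$.

\begin{lem}\label{l:tube}
Let $K$ bound a smooth connected surface $F\subset B^4$, let $\gamma\in\pi(K)$, and let $Q$ be a knot. Then $K\#Q\#-Q$ bounds a smooth surface $F'$, of genus one more than that of $F$, over which the following hold: all relations which hold over $F$, the relation $[t,\gamma]=1$, and the relations $\bar c=\gamma c\gamma^{-1}$ for $c\in\pi(Q)$.
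\end{lem}

\begin{proof}
Represent $\gamma$ by an embedded arc which meets $F$ only at its two ends, both close to the base point. Attach a thin tube to $F$ along the arc, compatibly with the orientation. Removing an arc from a 4--manifold does not change its fundamental group, so the old relations persist. Sliding a meridian along the tube gives $[t,\gamma]=1$.

On the new surface choose a properly embedded arc $\delta$ which begins and ends on $K$ near the base point and runs once over the tube. It has a neighborhood $(B^3,B^1)\times\delta$. Replace the unknotted arc $B^1$ with an arc knotted as $Q$. This gives a surface $F'$ of the same genus, with boundary $K\#Q\#-Q$, and all the previous relations persist.

The annulus $c\times\delta$ conjugates $c$ to $\bar c$ by the path $\{*\}\times\delta$, where $*\in\partial B^3$. Suitably oriented, this path represents $\gamma t^k$ for some $k$. We may change the product structure of the neighborhood by full rotations about $B^1$, and so arrange $k=0$.
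\end{proof}

An equation between two meridians is equivalent to a relation of the form $[t,\gamma]=1$. Taking $Q$ trivial, we can therefore impose any such equation at the cost of one handle.

\begin{lem}\label{l:null}
Let $K$ bound a locally flat surface $F\subset B^4$, and let $\eta$ be an unlink in $S^3\setminus K$ whose components are null--homotopic in $B^4\setminus F$. Then every infection of $K$ along $\eta$ bounds a locally flat surface in $B^4$ homeomorphic to $F$.
\end{lem}

\begin{proof}
We treat one component at a time, allowing the ambient manifold to be any compact contractible topological 4--manifold $Z$. Call the component $\eta_1$ and its companion $J$. The complement of $F$ is smoothable away from a point~\cite[Section~8.2]{FQ}, so $\eta_1$ bounds a generically immersed disc in it, say with $k$ double points.

Let $\kappa\cong\natural^kS^1\times B^3$ be a neighborhood of the disc. In the standard picture of a kinky handle~\cite[Section~6.1]{GS}, $\eta_1$ is an unknot and $\partial\kappa$ is the 0--surgery on the untwisted Whitehead doubles of $k$ parallel meridians of $\eta_1$. The 0--framing of $\eta_1$ in this picture is the framing for which $\eta_1$ and its push--off bound chains with zero intersection number. Since $Z$ is acyclic, it agrees with the Seifert framing in $\partial Z$.

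Infecting $\partial\kappa$ along $\eta_1$ therefore gives the 0--surgery $Y$ on an untwisted Whitehead double of the link formed by $k$ untwisted parallel copies of $J$. That link is a boundary link. Whitehead doubles of boundary links are topologically slice, by discs whose exterior has free fundamental group generated by meridians~\cite{Fr,FT}; see also~\cite{CKP}. Let $\kappa'$ be such an exterior. Then $\partial\kappa'=Y$, and $\kappa'$ has the homology of $\kappa$.

We have two surjections of $\pi_1(Y)$ onto free groups of rank $k$. One is induced by $Y\subset\kappa'$, and the other by the degree one map $Y\to\partial\kappa\subset\kappa$. Both are isomorphisms on $H_1$. By Stallings' theorem~\cite{St}, the kernel of each is the intersection of the lower central series, so they differ by an isomorphism $\pi_1(\kappa')\cong\pi_1(\kappa)$.

Now replace $\kappa$ with $\kappa'$ inside $Z$. The boundary is infected along $\eta_1$. By van Kampen's theorem and the Mayer--Vietoris sequence, the new manifold is contractible, the group of the complement of $F$ is unchanged, and the other components of $\eta$ are still null--homotopic there. After the last step we have a contractible manifold bounded by $S^3$, which is homeomorphic to $B^4$~\cite{FQ}.
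\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
Let $z$ be an integer solution of $\DD_m$. By Lemma~\ref{l:null} it is enough to find a surface of genus $n$ bounded by $R$ over which (R1)--(R6) hold.

Start with the usual ribbon disc for the sum of the knots $X\#-X$, where $X$ runs over the summands other than the $Q_e$. The relations (R6) hold over this disc. For each $e=(i,j,l)$, apply Lemma~\ref{l:tube} with $Q=Q_e$ and $\gamma=w_eh^{z_i}$. The boundary is now $R$. Then add one handle for each of the following equations between meridians:
\begin{gather*}
t_i=b^{z_i}tb^{-z_i},\qquad y_i=b^{z_i}yb^{-z_i},\qquad s_k=t,\\
hp_ih^{-1}=X_ip_iX_i^{-1},\qquad q_e=p_0,\qquad q'_e=p_j .
\end{gather*}
We have used one handle for each copy of $B$, so the genus is $n$.

Since $h$ is central in $\pi(T)$, the relations (R1), (R2) and (R4) hold. By~\eqref{e:klein},
\[
X_i=b^{z_i}ub^{-z_i}u^{-1}=b^{2z_i},
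\]
and this gives (R3). In particular $X_j$ commutes with $h$, so (R2) yields $h^kp_jh^{-k}=X_j^kp_jX_j^{-k}$ for all $k\in\Z$. Therefore
\[
\bar q'_e=(w_eh^{z_i})\,p_j\,(w_eh^{z_i})^{-1}=(w_eX_j^{z_i})\,p_j\,(w_eX_j^{z_i})^{-1},
\]
and $X_j^{z_i}=b^{2z_iz_j}=X_l$. The same computation applies to $\bar q_e$, with $X_0^{z_i}=X_i$. This proves (R5).
\end{proof}

\section{Algebraic interlude}\label{s:alg}

Let $H$ be the Alexander module of $L_m$, identified with those of $R$ and $R_0$. It is an orthogonal sum $H_+\oplus H_-$ for the Blanchfield form, where
\[
H_+\cong\La/\Phi\oplus(\La/\Phi^2)^n
\]
and $v\mapsto\bar v$ is an anti--isometry $H_+\to H_-$. For $e\in\PP$ let
\[
\xi_e=\fx{q_e}+t\fx{q'_e}
\]
be the class of the infection curve in $Q_e$. Then $\bar\xi_e$ is the class of the one in $-Q_e$. We keep the same names for the images of elements in a quotient of $H$.

\begin{prop}\label{p:alg}
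Let $N\subset H$ be a submodule containing the classes of the relators {\rm(R1)--(R6)}. Suppose that in $A=H/N$, for every $e\in\PP$,
\begin{enumerate}
\item[(a)] $\Z[t^{\pm1}]\,\xi_e=\Z[t^{\pm1}]\,\bar\xi_e$;
\item[(b)] $\bar\xi_e\in t^k\,\Q[t^{\pm6}]\,\xi_e$ for some $k\in\Z$.
\end{enumerate}
Then either $\DD_m$ has a solution in $\frac12\Z$, or $N/(N\cap N^\perp)$ cannot be generated by fewer than $2g$ elements.
\end{prop}

Put $\ep=t^6-1$. In $\La/\Phi^2$ this is a unit multiple of $\Phi$, and
\begin{equation}\label{e:eps}
\ep^2=0,\qquad \ep=-2(t^3+1).
\end{equation}

\begin{lem}\label{l:half}
Let $\xi,\bar\xi\in A$ satisfy {\rm(a)} and {\rm(b)}. If $\ep\xi=\ep\bar\xi\neq0$, then $\bar\xi-\xi=c\,\ep\xi$ for some $c\in\frac12\Z$.
\end{lem}

\begin{proof}
We have $\La\xi\cong\La/\Phi^2$, so $\bar\xi=\theta\xi$ for a unique $\theta\in\La/\Phi^2$, and $\theta\equiv1\bmod\Phi$. By (b), $\theta\in t^k(\Q+\Q\ep)$. Reducing modulo $\Phi$ shows that the $k$--th power of a primitive sixth root of unity is rational, so $3$ divides $k$. By~\eqref{e:eps} the subring $\Q+\Q\ep$ contains $t^{\pm3}$. Hence $\theta=1+c\ep=1-2c(t^3+1)$ with $c\in\Q$. By (a), $\theta$ lies in the image of $\Z[t^{\pm1}]$, which is the $\Z$--span of the $\Q$--basis $1,t,t^2,t^3$. Thus $2c\in\Z$.
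\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:alg}]
The relations (R1)--(R6) hold in the affine action of $\pi(R)$ on $A$. The element $h$ commutes with $t$ and has exponent sum $6$, so it acts as multiplication by $t^6$. From (R1), (R2) and (R4) we get
\begin{equation}\label{e:lin}
\ep\fx{t_i}=\ep\fx{y_i}=\fx{s_k}=w_e=0,\qquad \ep\fx{p_i}=X_i .
\end{equation}
In particular $\ep X_i=0$. For $e=(i,j,l)$, the relations (R4) and (R5) give
\begin{equation}\label{e:q}
\fx{q_e}=\fx{p_0},\quad \fx{q'_e}=\fx{p_j},\quad \fx{\bar q_e}=\fx{p_0}+X_i,\quad \fx{\bar q'_e}=\fx{p_j}+X_l .
\end{equation}
Consequently
\begin{equation}\label{e:xi}
\bar\xi_e-\xi_e=X_i+tX_l,\qquad \ep\xi_e=\ep\bar\xi_e=X_0+tX_j .
\end{equation}
Note that $1+t$ is invertible on $A$.

\emph{First case: $X_0\neq0$.} Apply Lemma~\ref{l:half} to $e=(i,0,i)$. By~\eqref{e:xi} it gives $X_i=z_iX_0$ with $z_i\in\frac12\Z$. Put $z_0=1$. By (R3), $z$ satisfies the linear equations of $\DD_m$. The elements $X_0$ and $tX_0$ are linearly independent over $\Q$. So the lemma applies to every $e=(i,j,l)\in\PP$, and it gives
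\[
z_iX_0+z_l\,tX_0=c\,(X_0+z_j\,tX_0)
\]
for some rational $c$. Hence $c=z_i$ and $z_l=z_iz_j$. Thus $z$ solves $\DD_m$.

\emph{Second case: $X_0=0$.} We claim that every $X_i$ vanishes. Let $i'$ be as in Lemma~\ref{l:dio}(3), so that $X_{i'}=-X_i$. Condition (a) for $(i,0,i)$ and $(i',0,i')$ says that $\fx{p_0}+X_i$ and $\fx{p_0}-X_i$ each generate the same $\Z[t^{\pm1}]$--module as $\fx{p_0}$. If $\fx{p_0}=0$ the claim follows. Otherwise, since $\ep\fx{p_0}=0$, this module is free of rank one over the Eisenstein integers $\Z[t]/\Phi$. Then $\fx{p_0}\pm X_i=\omega_\pm\fx{p_0}$, where $\omega_\pm$ are roots of unity with $\omega_++\omega_-=2$. So $\omega_\pm=1$, and the claim holds.

Let $H[\Phi]$ be the kernel of $\Phi$ on $H$, and let $P=\{\bar v-v\mid v\in H_+\}$. By the claim, \eqref{e:q} and (R6) we have $P\subset N$. Also $b=\frac12X_0$ lies in $N$. By~\eqref{e:lin} and~\eqref{e:q}, so does $\ep$ times the generator of each summand $\La/\Phi^2$ of $H_+$. Therefore $N$ contains
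\[
N_0=P+H[\Phi]=P\oplus H_+[\Phi].
\]
Since $P^\perp=P$ and $H[\Phi]^\perp=\Phi H$, we get $N^\perp\subset N_0^\perp=P\cap\Phi H=\Phi P$. It follows that $N/(N\cap N^\perp)$ has the subquotient
\[
N_0/\Phi P\cong P/\Phi P\oplus H_+[\Phi]\cong(\La/\Phi)^{2g}.
\]
Over a principal ideal domain, a subquotient never needs more generators than the module itself.
\end{proof}

\section{Proof of Theorem~\ref{t:main}: second half}\label{s:second}

Suppose that $\gt(L_m)<g$. Then $L_m$ bounds a locally flat surface $F\subset B^4$ of genus $n$. We shall show that $m\in S$, by checking the hypotheses of Proposition~\ref{p:alg} and excluding its second alternative.

Trivialize the normal bundle of $F$ so that push--offs of curves on $F$ are null--homologous in the exterior. Let $V$ be a handlebody of genus $n$, and view $F$ as the complement of a disc in $\partial V$. Glue $V\times S^1$ to the exterior along $F\times S^1$. We obtain a compact topological 4--manifold $W$ with boundary $M=M(L_m)$, such that $H_1(M;\Z)\to H_1(W;\Z)$ is an isomorphism and $\chi(W)=2n$. By duality $H_3(W)=0$. Hence $b_2(W;\F)=2n$ for every field $\F$, and by specialization at $t=1$,
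\begin{equation}\label{e:b2}
\dim_{\F(t)}H_2(W;\F(t))\le 2n .
\end{equation}
Let $N$ be the kernel of the map $H=H_1(M;\La)\to H_1(W;\La)$.

\begin{lem}\label{l:gen}
The module $N/(N\cap N^\perp)$ is generated by $2n$ elements.
\end{lem}

\begin{proof}
The boundary map sends $H_2(W,M;\La)$ onto $N$. By duality and~\eqref{e:b2}, the quotient of $H_2(W,M;\La)$ by its torsion submodule is free of rank at most $2n$. So it suffices to show that $\partial x\in N^\perp$ for each torsion element $x$. For $v\in H$, the Blanchfield pairing of $\partial x$ with $v$ equals, up to sign, the linking pairing in $W$ of $x$ with the image of $v$ (see the proof of~\cite[Theorem~4.4]{COT1}). It therefore vanishes when $v\in N$.
\end{proof}

We recall two properties of the von Neumann invariant $\rho(Y,\phi)$ of a closed oriented 3--manifold $Y$ with a homomorphism $\phi\colon\pi_1(Y)\to\Gamma$. See~\cite[Section~5]{COT1}, \cite[Proposition~3.2]{COT2}, \cite[Lemma~2.3]{CHL} and~\cite{CO}.
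\begin{itemize}
\item If $\phi$ extends over a compact oriented topological 4--manifold bounded by $Y$, then $\rho(Y,\phi)$ is the $L^2$--signature of that manifold minus its ordinary signature. The $L^2$--signature is bounded in absolute value by the second $L^2$--Betti number.
\item Suppose that $Y$ is infected along a curve $\eta$ by a knot $J$, and that $\phi$ is pulled back by the degree one map. Then $\rho$ changes by the average of the Levine--Tristram signatures of $J$ over the $a$--th roots of unity, where $a$ is the order of $\phi(\eta)$. For $a=\infty$ the average is over the circle.
\end{itemize}
The signature function of the trefoil has absolute value $2$ for arguments in $(\pi/3,5\pi/3)$ and vanishes for arguments in $(-\pi/3,\pi/3)$. So if $\sigma(a)$ denotes the absolute value of its average, then
\begin{equation}\label{e:sigma}
\sigma(1)=0,\qquad \sigma(\infty)=\tfrac43,\qquad 1\le\sigma(a)\le2\quad\text{for prime powers } a>1 .
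\end{equation}

Let $\cA=H_1(W;\Z[t^{\pm1}])$. We attach to the $\nu$--th constraint a pair $\xi_\nu,\xi'_\nu\in\cA$. For $e\in\PP$ we take the classes of the two infection curves in $Q_e$ and $-Q_e$. For a relation, $\xi_\nu$ is the class of the relator and $\xi'_\nu=0$.

\begin{lem}\label{l:sig}
Let $k\in\{1,6\}$, let $\ell$ be a prime, and let $f\colon\cA\to E$ be a map of $\Z[t^{\pm k}]$--modules, where $E$ is countable and all its $\Z$--torsion is $\ell$--primary. Put
\[
\delta_\nu=\sum_{i=0}^{k-1}\Bigl(\sigma\bigl(\ord f(t^i\xi_\nu)\bigr)-\sigma\bigl(\ord f(t^i\xi'_\nu)\bigr)\Bigr).
\]
If $\delta_{\nu'}=0$ for all $\nu'>\nu$, then $|\delta_\nu|<1$.
\end{lem}

\begin{proof}
Let $W_k$ be the $k$--fold cyclic cover of $W$, with boundary $M_k$. The map $f$ defines a homomorphism $\phi\colon\pi_1(W_k)\to\Gamma=E\rtimes k\Z$. We claim that
\begin{equation}\label{e:l2}
b_2^{(2)}(W_k,\phi)\le 2nk .
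\end{equation}
By~\eqref{e:b2} we have $\dim H_2(W_k;\F_\ell(t^k))\le2nk$. So it suffices to show that the von Neumann rank of a matrix over $\Z\Gamma$ is at least the rank of its image over $\F_\ell(t^k)$. Passing to a submatrix, we may assume that the matrix is square and that its image is nonsingular.

The group $E$ lies in Strebel's class $D(\F_\ell)$; see~\cite{Str} and~\cite[Section~6]{CO}. This means that a map of free $\F_\ell E$--modules is injective whenever it becomes injective after tensoring with $\F_\ell$. Hence our matrix is injective over $\F_\ell\Gamma$, therefore over $\Z\Gamma$, and therefore over $\C\Gamma$. Since $\Gamma$ is amenable, it has full von Neumann rank~\cite[Theorem~6.37]{Lu}. This proves~\eqref{e:l2}.

The estimate applies equally to the homomorphism $\phi_0$ given by $E=0$. The ordinary signatures cancel, and we get
\[
|\rho(M_k,\phi)-\rho(M_k,\phi_0)|\le4nk\le 24n .
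\]
The manifold $M_k$ is obtained from the $k$--fold cover of $M(R_0)$ by infecting along the $k$ lifts of each infection curve, and both homomorphisms are pulled back from that cover. The companion in $-Q_e$ is the mirror image of the one in $Q_e$. The infections therefore change the invariant of $\phi$ by $\pm\sum N_\nu\delta_\nu$, and they do not change that of $\phi_0$. By~\eqref{e:N},
\[
\Bigl|\sum_\nu N_\nu\delta_\nu\Bigr|\le 2C_0+24n=C_1 .
\]
Each $\delta_{\nu'}$ has absolute value at most $12$, and $C_1+12\sum_{\nu'<\nu}N_{\nu'}<N_\nu$. The lemma follows.
\end{proof}

\begin{lem}\label{l:match}
For every $\nu$ we have $\Z[t^{\pm1}]\,\xi_\nu=\Z[t^{\pm1}]\,\xi'_\nu$ in $\cA$. Moreover, in $\cA\otimes\Q$ we have $t^i\xi'_\nu\in\Q[t^{\pm6}]\,\xi_\nu$ for some $i$.
\end{lem}

\begin{proof}
We prove the first statement by descending induction on $\nu$, using Lemma~\ref{l:sig} with $k=1$. Assume it for all $\nu'>\nu$. Then $f(\xi_{\nu'})$ and $f(\xi'_{\nu'})$ have the same order for every $f$, so $\delta_{\nu'}=0$. Suppose that $\xi_\nu\notin\Z[t^{\pm1}]\xi'_\nu$. Then for some prime $\ell$ the element $\xi_\nu$ survives in
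\[
E=\bigl(\cA/\Z[t^{\pm1}]\xi'_\nu\bigr)\otimes\Z_{(\ell)},
\]
whereas $\xi'_\nu$ does not. By~\eqref{e:sigma} we get $\delta_\nu\geq1$, contrary to Lemma~\ref{l:sig}. The opposite inclusion is proved in the same way.

For the second statement fix $\nu$, and take $k=6$ and
\[
E=(\cA\otimes\Q)/\Q[t^{\pm6}]\xi_\nu .
\]
Every nonzero element of $E$ has infinite order, so each $\delta_{\nu'}$ is an integer multiple of $\frac43$. By Lemma~\ref{l:sig} and descending induction, all of them vanish. Thus $f$ kills as many of the six elements $t^i\xi'_\nu$ as it does of the six elements $t^i\xi_\nu$. It kills $\xi_\nu$, so it kills some $t^i\xi'_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(3)]
The quotient $H/N$ embeds in $\cA\otimes\Q$. Lemma~\ref{l:match} shows that $N$ contains the classes of the relators, and that conditions (a) and (b) of Proposition~\ref{p:alg} hold. Since $2n<2g$, Lemma~\ref{l:gen} excludes the second alternative of that proposition. So $\DD_m$ has a solution in $\frac12\Z$, and $m\in S$ by Lemma~\ref{l:dio}.

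Hence for $m\notin S$ we have $g\le\gt(L_m)=\gt(K_m)\le g_4(K_m)=g$.
\end{proof}

\begin{thebibliography}{MRST}

\bibitem[BFLL]{BFLL} S.~Baader, P.~Feller, L.~Lewark and L.~Liechti, \emph{On the topological 4--genus of torus knots}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[BLMT]{BLMT} S.~Baader, L.~Lewark, F.~Misev and P.~Tru\"ol, \emph{3--braid knots with maximal 4--genus}, arXiv:2303.11918.

\bibitem[BPR]{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem[BF]{BF} M.~Borodzik and P.~Feller, \emph{Up to topological concordance links are strongly quasipositive}, J. Math. Pures Appl. \textbf{132} (2019); arXiv:1802.02493.

\bibitem[Ch]{Ch} J.~C.~Cha, \emph{Topological minimal genus and $L^2$--signatures}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[CKP]{CKP} J.~C.~Cha, M.~H.~Kim and M.~Powell, \emph{A family of freely slice good boundary links}, arXiv:1807.05474.

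\bibitem[CMP]{CMP} J.~C.~Cha, A.~N.~Miller and M.~Powell, \emph{Two--solvable and two--bipolar knots with large four--genera}, Math. Res. Lett. \textbf{28} (2021).

\bibitem[CO]{CO} J.~C.~Cha and K.~E.~Orr, \emph{$L^2$--signatures, homology localization, and amenable groups}, Comm. Pure Appl. Math. \textbf{65} (2012).

\bibitem[CG]{CG} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$--cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985).

\bibitem[CD]{CD} T.~D.~Cochran and C.~W.~Davis, \emph{Counterexamples to Kauffman's conjectures on slice knots}, Adv. Math. \textbf{274} (2015).

\bibitem[CFT]{CFT} T.~D.~Cochran, S.~Friedl and P.~Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. \textbf{84} (2009).

\bibitem[CHL]{CHL} T.~D.~Cochran, S.~Harvey and C.~Leidy, \emph{Knot concordance and higher--order Blanchfield duality}, Geom. Topol. \textbf{13} (2009).

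\bibitem[COT1]{COT1} T.~D.~Cochran, K.~E.~Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$--signatures}, Ann. of Math. \textbf{157} (2003).

\bibitem[COT2]{COT2} T.~D.~Cochran, K.~E.~Orr and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. \textbf{79} (2004).

\bibitem[CT]{CT} T.~D.~Cochran and P.~Teichner, \emph{Knot concordance and von Neumann $\rho$--invariants}, Duke Math. J. \textbf{137} (2007).

\bibitem[FM]{FM} P.~Feller and D.~McCoy, \emph{On 2--bridge knots with differing smooth and topological slice genera}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem[Fr]{Fr} M.~H.~Freedman, \emph{A new technique for the link slice problem}, Invent. Math. \textbf{80} (1985).

\bibitem[FQ]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4--manifolds}, Princeton University Press, 1990.

\bibitem[FT]{FT} M.~H.~Freedman and P.~Teichner, \emph{4--manifold topology II: Dwyer's filtration and surgery kernels}, Invent. Math. \textbf{122} (1995).

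\bibitem[Gi]{Gi} P.~M.~Gilmer, \emph{On the slice genus of knots}, Invent. Math. \textbf{66} (1982).

\bibitem[GS]{GS} R.~E.~Gompf and A.~I.~Stipsicz, \emph{4--manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem[KM]{KM} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{Gauge theory for embedded surfaces, I}, Topology \textbf{32} (1993).

\bibitem[Le]{Le} L.~Liechti, \emph{Positive braid knots of maximal topological 4--genus}, arXiv:1511.03883.

\bibitem[Li1]{Li1} P.~Lisca, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. \textbf{11} (2007).

\bibitem[Li2]{Li2} P.~Lisca, \emph{Sums of lens spaces bounding rational balls}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem[Lu]{Lu} W.~L\"uck, \emph{$L^2$--invariants: theory and applications to geometry and $K$--theory}, Springer, 2002.

\bibitem[Ma]{Ma} Yu.~V.~Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

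\bibitem[MRST]{MRST} A.~de~Mesmay, Y.~Rieck, E.~Sedgwick and M.~Tancer, \emph{The unbearable hardness of unknotting}, arXiv:1810.03502.

\bibitem[Ru1]{Ru1} L.~Rudolph, \emph{Algebraic functions and closed braids}, Topology \textbf{22} (1983).

\bibitem[Ru2]{Ru2} L.~Rudolph, \emph{Braided surfaces and Seifert ribbons for closed braids}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem[Ru3]{Ru3} L.~Rudolph, \emph{Some topologically locally--flat surfaces in the complex projective plane}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem[Ru4]{Ru4} L.~Rudolph, \emph{Quasipositivity as an obstruction to sliceness}, Bull. Amer. Math. Soc. \textbf{29} (1993).

\bibitem[St]{St} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965).

\bibitem[Str]{Str} R.~Strebel, \emph{Homological methods applied to the derived series of groups}, Comment. Math. Helv. \textbf{49} (1974).

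\end{thebibliography}

\end{document}
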